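\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\EMD}{\mathrm{EMD}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ourresults}{\medskip\noindent\textbf{Our contribution. }}

\title{Nearest Neighbor Search for the Earth Mover's Distance\\ and Polytopal Norms via Entropic Embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For nearest neighbor search (NNS) under the earth mover's distance (EMD), the approximation achievable with polynomial space and sublinear query time has been logarithmic since the work of Charikar [STOC 2002] and Indyk and Thaper [2003]. For sets of $s$ points in high dimension the best known factor is $\tilde O(\log s)$, due to Jayaram, Waingarten, and Zhang [STOC 2024].

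We improve these bounds exponentially. For every fixed $\eps>0$ we obtain approximation $O(\log\log s)$ for $s$-point sets in $\ell_1^d$ or $\ell_2^d$, with space and preprocessing time $n^{1+\eps}\poly(s,d)$, and query time $n^{\eps}\poly(s,d)$. For distributions over an arbitrary $N$-point metric, including the planar grid, the approximation is $O(\log\log N)$.

Both results follow from a general theorem: every norm whose unit ball has $m$ \emph{vertices} admits efficient NNS with approximation $O(\log\log m)$. This is the polar counterpart of Indyk's theorem on norms whose unit ball has $m$ \emph{facets}. The main tool is a data dependent embedding into the Kullback--Leibler divergence.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The Earth Mover's Distance}
In the $c$-approximate nearest neighbor search problem ($c$-NNS) we preprocess a set $P$ of $n$ points in a metric space $(X,d_X)$. Given a query $q\in X$, we must return, with probability at least $\frac23$, a point of $P$ within distance $c\cdot\min_{p\in P}d_X(q,p)$ of $q$. Which spaces allow a small $c$ together with near linear space and sublinear query time?

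Filtser \cite{Fil23} approached this question through locality sensitive orderings, and obtained data structures for doubling, minor free, and general metrics, whose points are given short artificial labels. That model imitates spaces where a point comes with a description that already determines its distances. Even for the classical spaces of this kind, the question is far from settled (see \cite{AIR18}). A prominent example is the earth mover's distance.

\begin{definition}[EMD]
Let $x,y$ be finitely supported probability measures on a metric space $(\Omega,\rho)$, called the \emph{ground metric}. Then $\EMD(x,y)=\min_\Gamma\sum_{a,b}\Gamma(a,b)\rho(a,b)$, where $\Gamma$ ranges over the couplings of $x$ and $y$.
\end{definition}

For uniform measures on $s$ points, this is $\frac1s$ times the cost of a minimum weight perfect matching. The standard approach to NNS under EMD is to embed it into $\ell_1$. This gives approximation $O(\log\Delta)$ over the grid $[\Delta]^2$ \cite{Cha02,IT03}, $O(\log N)$ over an $N$-point metric \cite{Cha02,FRT04}, and $O(\log^2s)$ for $s$-point sets in high dimension \cite{AIK08}. Jayaram, Waingarten, and Zhang \cite{JWZ24} improved the last bound to $\tilde O(\log s)$ using data dependent hashing.

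These methods cannot go much further. An embedding into $\ell_1$ has distortion $\Omega(\sqrt{\log\Delta})$ over the grid \cite{NS07}, and $\Omega(\log N)$ over the $N$-point hypercube \cite{KN06}. The bound of \cite{JWZ24} is optimal, up to $\poly(\log\log s)$ factors, among data dependent hashing schemes in which close points collide with constant probability.

\ourresults We reduce the approximation from logarithmic to doubly logarithmic in all three settings; see Table~\ref{tab:EMD}. Throughout, the degrees of the polynomials in the running times are absolute constants.

\begin{restatable}{theorem}{PointSets}\label{thm:pointsets}
Fix $\eps\in(0,1)$ and $r\in[1,2]$. Probability measures supported on at most $s$ points of $\ell_r^d$ admit an $O_\eps(\log\log s)$-NNS under EMD, with space and preprocessing time $n^{1+\eps}\poly(s,d)$, and query time $n^\eps\poly(s,d)$.
\end{restatable}

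\begin{restatable}{theorem}{Finite}\label{thm:finite}
Fix $\eps\in(0,1)$. Probability measures on any given $N$-point metric space admit an $O(\eps^{-1}\log\log N)$-NNS under EMD, with space and preprocessing time $n^{1+\eps}\poly(N)$, and query time $n^\eps\poly(N)$.
\end{restatable}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|}
\hline
Objects & Approximation & Ref\\ \hline
Measures on the grid $[\Delta]^2$ & $O(\log\Delta)$ & \cite{Cha02,IT03}\\
 & $O(\log\log\Delta)$ & Theorem~\ref{thm:finite}\\ \hline
Measures on an $N$-point metric & $O(\log N)$ & \cite{Cha02,FRT04}\\
 & $O(\log\log N)$ & Theorem~\ref{thm:finite}\\ \hline
Sets of $s$ points in $\ell_r^d$, $r\in[1,2]$ & $O(\log^2 s)$ & \cite{AIK08}\\
 & $\tilde O(\log s)$ & \cite{JWZ24}\\
 & $O(\log\log s)$ & Theorem~\ref{thm:pointsets}\\ \hline
\end{tabular}
\caption{Previous and new results on NNS under EMD, with space $n^{1+\eps}$ and query time $n^\eps$ for fixed $\eps>0$, up to factors polynomial in the size of a single object.}\label{tab:EMD}
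\end{table}

\subsection{Polytopal Norms}
Indyk \cite{Ind01} constructed an $O(\log\log m)$-NNS for $\ell_\infty^m$, and hence for every norm whose unit ball is a polytope with $m$ facets. His bound is tight for decision trees \cite{ACP08}. Many norms are instead defined by a minimum over decompositions, and their unit balls have few vertices but exponentially many facets. EMD over an $N$-point metric is such a norm, with fewer than $N^2$ vertices. Another is the $\ell_1$ distance modulo a linear subspace. To our knowledge, no analog of Indyk's theorem was known for this class.

\ourresults We prove that few vertices are as good as few facets.

\begin{restatable}{theorem}{Polytope}\label{thm:polytope}
Fix $\eps\in(0,1)$. Let $\|\cdot\|$ be a norm on $\R^d$ whose unit ball is the convex hull of $m$ given vectors, and which can be evaluated in $\poly(m)$ time. Then $(\R^d,\|\cdot\|)$ admits an $O(\eps^{-1}\log\log m)$-NNS with space and preprocessing time $n^{1+\eps}\poly(m)$, and query time $n^\eps\poly(m)$.
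\end{restatable}

The norm is the value of a linear program, so the assumption on its evaluation holds whenever the inputs have $\poly(m)$ bits.

\subsection{Spanners}
A $t$-spanner of a finite metric space is a graph on its points, weighted by the metric, whose shortest paths approximate all distances within a factor $t$. Andoni, Paez, Singal, and Zhang \cite{APSZ26} reduced the fast construction of spanners to NNS.

\ourresults As our preprocessing time is almost linear, their reduction yields spanners under EMD with stretch $O(\log\log s)$ in almost linear time (Corollary~\ref{cor:spanner}).

\subsection{Technical Ideas}

\paragraph{Entropic embedding.}
Let $V$ be the matrix whose columns are the $m$ vertices. A point $x$ of the unit ball equals $Vu$ for a probability vector $u$. For EMD, $u$ is a flow. We would like to hash $x$ by sampling a vertex from $u$, but close points may have very different representations. We therefore choose $u$ to minimize
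\[
\|x-Vu\|+T\cdot\KL(u\,\|\,\nu),
\]
for a \emph{prior} $\nu$ and a \emph{temperature} $T$. The second term makes the minimizer stable: close points receive distributions at small divergence.

At temperature about $1/\log m$ the regularization is negligible, so the minimum is close to $0$. At a large constant temperature the minimizer stays near $\nu$, so the minimum is about the distance from $x$ to the single point $V\nu$. We pass from one extreme to the other by doubling the temperature $O(\log\log m)$ times. At each doubling we replace the prior by the average minimizer of the data set. The minimum then grows only to the extent that the minimizer of $x$ differs from this average. Consequently, either $x$ is close to one fixed center, or a sample from its minimizers distinguishes it from a typical data point. The approximation factor is the number of doublings.

\paragraph{From the embedding to a data structure.}
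Imagine that the query repeatedly samples from its image, while we update a posterior distribution on the data set and recompute the embedding. Each sample supplies a constant amount of evidence against the data set as a whole, and much less against the true neighbor. There are too many possible transcripts to prepare for all of them. Instead we draw a few transcripts in advance, without reference to the query, and use them as filters. A single sample may carry as many as $\log m$ bits, so we use filters of many different selectivities. This allows collision probabilities that are polynomially small in $m$, which is how we avoid the barrier for hashing mentioned above.

\paragraph{High dimensional point sets.}
We use the supports of $\poly(s)$ random data measures as landmarks. If the query is close to the landmarks, we move all the measures onto them and apply Theorem~\ref{thm:polytope}. Otherwise, much of the query lies in regions that few data measures visit, and ordinary hashing of the ground space narrows the search.

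\subsection{Related Work}
The use of data dependent embeddings with an average guarantee goes back to Andoni, Naor, Nikolov, Razenshteyn, and Waingarten \cite{ANNRW18a,ANNRW18b}, Naor \cite{Nao21}, and Kush, Nikolov, and Tang \cite{KNT21}. For general $d$-dimensional norms, \cite{ANNRW18a} obtain approximation $O(\log d)$ in the cell probe model. For EMD this is again logarithmic. Closest in spirit to our work is that of Andoni and Shekel Nosatzki \cite{AN25}, who used average embeddings into similarity measures, such as the weighted Jaccard coefficient, for NNS in $\ell_p$ and under edit distance. For planar EMD, constant approximation is possible with sketches of size $\Delta^{\alpha}$, for any constant $\alpha>0$ \cite{ADIW09}. The resulting data structures use superpolynomial space.

Several ingredients of our proofs are classical. Replacing the prior by the average minimizer is the step of the Blahut--Arimoto algorithm \cite{Ari72,Bla72}. The stability of the minimizer rests on the three point inequality of Chen and Teboulle \cite{CT93}. Entropic regularization is widely used for computing transport plans \cite{Cut13}. Our filters follow the framework of locality sensitive filtering \cite{BDGL16,ALRW17,CP17}, and drawing transcripts in advance is standard in channel simulation \cite{HJMR10}. The landmark argument is that of Thorup and Zwick \cite{TZ05}. Sampling data measures to separate dense from sparse regions of the ground space appears in \cite{JWZ24}.

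\section{Preliminaries}
We write $\log$ for the base $2$ logarithm and $\ln$ for the natural one. In asymptotic bounds, $\log\log x$ is understood to be at least $1$. We work in the real RAM model with access to random reals, and all time and space bounds are in expectation. Constant factors in these bounds may depend on $\eps$ and on the exponent $r$ of the ground norm.

For probability vectors $u,v$ with positive entries, $\KL(u\|v)=\sum_iu_i\ln(u_i/v_i)$. Pinsker's inequality states that $\KL(u\|v)\ge\frac12\|u-v\|_1^2$. For two coins with biases $a,b\in[\frac13,\frac23]$,
\begin{equation}\label{eq:coin}
2(a-b)^2\ \le\ \KL(a\|b)\ \le\ \frac{(a-b)^2}{b(1-b)}\ \le\ \tfrac32|a-b|.
\end{equation}
Suppose that two distributions first choose one of several disjoint blocks, with the same probabilities, and then an element of that block. Then their divergence is the weighted average of the divergences within the blocks.

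Over a finite ground metric, $\EMD(x,y)=\|x-y\|$ for a norm on the signed measures of total mass $0$, called the \emph{transport norm}. It is computed in strongly polynomial time by minimum cost flow \cite{Orl93}. Let $v_{ab}=(\delta_a-\delta_b)/\rho(a,b)$ for $a\ne b$. Each $v_{ab}$ has norm $1$, and a coupling $\Gamma$ gives the representation $x-y=\sum_{a\ne b}\Gamma(a,b)\rho(a,b)v_{ab}$. Hence the unit ball of the transport norm is the convex hull of the vectors $v_{ab}$.

In Sections~\ref{sec:embedding} and~\ref{sec:NNS}, $\|\cdot\|$ is a norm as in Theorem~\ref{thm:polytope}. Its unit ball is $K=\mathrm{conv}(v_1,\dots,v_m)$, and $V$ is the matrix with columns $v_i$. Note that $m\ge d+1\ge2$, and that $\|Vu\|\le\|u\|_1$ for every $u\in\R^m$. We set
\[
J=\lceil\log(5000\ln m)\rceil=O(\log\log m).
\]

\section{The Entropic Embedding}\label{sec:embedding}
The goal of this section is the following theorem. Its second item holds for every point of $K$, whether or not it belongs to the data set.

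\begin{theorem}[Entropic embedding]\label{thm:embedding}
Let $\mu$ be a probability measure on $n$ points of $K$, and let $\xi\in(0,\frac1{100}]$. In time $n\cdot\poly(m,\log\frac1\xi)$ one can deterministically compute a point $z\in K$, and a map $w$ from $K$ to positive probability vectors of length $Jm$, with the following properties. Writing $\bar w=\E_{y\sim\mu}w(y)$, for all $x,y\in K$:
\begin{enumerate}[noitemsep]
\item $\KL(w(x)\|w(y))\le J\|x-y\|+\xi$.
\item $\|x-z\|\le\frac1{20}+200\,\KL(w(x)\|\bar w)$.
\item $w(x)\le100m\cdot w(y)$ in every coordinate.
\end{enumerate}
The map is stored and evaluated in $\poly(m,\log\frac1\xi)$ space and time.
\end{theorem}

Let $U$ be the set of probability vectors in $\R^m$ whose entries are all at least $\frac1{100m}$. For $T>0$, $\nu\in U$ and $x\in K$, define
\[
F_x(u)=\|x-Vu\|+T\cdot\KL(u\|\nu),\qquad u\in U.
\]
This function is strictly convex. Denote its minimizer by $u_x$.

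\begin{lemma}[Stability]\label{lem:stable}
For all $u\in U$ we have $F_x(u)\ge F_x(u_x)+T\cdot\KL(u\|u_x)$. Moreover, for all $x,y\in K$ we have $T\cdot\KL(u_x\|u_y)\le2\|x-y\|$.
\end{lemma}
\begin{proof}
The difference $\KL(u\|\nu)-\KL(u\|u_x)$ is linear in $u$, so $\Psi(u)=F_x(u)-T\cdot\KL(u\|u_x)$ is convex. The term $\KL(u\|u_x)$ vanishes to second order at $u_x$. Thus the directional derivatives of $\Psi$ at $u_x$ into $U$ equal those of $F_x$, and are nonnegative. It follows that $u_x$ minimizes $\Psi$, which is the first assertion. Applying it to $y$, and using $F_x(u_x)\le F_x(u_y)$ and $|F_x-F_y|\le\|x-y\|$, we get
\[
T\cdot\KL(u_x\|u_y)\le\big(F_y(u_x)-F_x(u_x)\big)+\big(F_x(u_y)-F_y(u_y)\big)\le2\|x-y\|.\qedhere
\]
\end{proof}

Set $T_j=2^j/(100\ln m)$. By the choice of $J$ we have $50\le T_J<100$, and $\Sigma:=\sum_{j<J}T_j=T_J-T_0$ lies in $[49,100]$. Let $\nu_0$ be the uniform vector. Given priors $\nu_1,\dots,\nu_J\in U$, let $h_j(x)$ and $u_j(x)$ be the minimum and the minimizer of $F_x$ with $T=T_j$ and $\nu=\nu_j$.

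\begin{lemma}[Telescoping]\label{lem:telescope}
For any choice of the priors $\nu_1,\dots,\nu_J\in U$, and every $x\in K$,
\[
\|x-V\nu_J\|\ \le\ \tfrac1{25}+2\sum_{j=0}^{J-1}T_j\cdot\KL\big(u_j(x)\,\|\,\nu_{j+1}\big).
\]
\end{lemma}
\begin{proof}
Write $x=Vu$ for a probability vector $u$, and let $u'=0.99u+0.01\nu_0\in U$. Then $\|x-Vu'\|\le0.02$ and $\KL(u'\|\nu_0)\le\ln m$. Hence $h_0(x)\le0.03$.

Next, use $u_j(x)$ as a feasible solution at level $j+1$. As $\|x-Vu_j(x)\|\le h_j(x)$ and $T_{j+1}=2T_j$,
\[
h_{j+1}(x)\le h_j(x)+2T_j\cdot\KL(u_j(x)\|\nu_{j+1}).
\]

Finally, let $\lambda=\|u_J(x)-\nu_J\|_1$. By Pinsker's inequality,
\[
\lambda\le\tfrac{T_J}{2}\lambda^2+\tfrac1{2T_J}\le T_J\cdot\KL(u_J(x)\|\nu_J)+0.01.
\]
Therefore $\|x-V\nu_J\|\le\|x-Vu_J(x)\|+\lambda\le h_J(x)+0.01$. Combining the three estimates proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
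Each $F_x$ is a convex, $\poly(m)$-Lipschitz function on the explicit simplex $U$, and we can evaluate it. The ellipsoid method minimizes such a function to additive error $\eta$, deterministically, in $\poly(m,\log\frac1\eta)$ time and evaluations \cite[Section 4.3]{GLS88}. By Lemma~\ref{lem:stable} and Pinsker's inequality, a near minimizer is close to the minimizer. Thus we can compute a vector $\tilde u_j(x)\in U$ with $\|\tilde u_j(x)-u_j(x)\|_1\le\xi/(20000m)$. On $U$, the divergence is $100m$-Lipschitz in each argument with respect to $\ell_1$. So replacing $u_j(x)$ by $\tilde u_j(x)$ in one argument changes a divergence by at most $\xi/200$.

For $j=0,\dots,J-1$ in turn, set $\nu_{j+1}=\E_{y\sim\mu}\tilde u_j(y)\in U$. Define
\[
z=V\nu_J,\qquad w(x)_{j,i}=\frac{T_j}{\Sigma}\cdot\tilde u_j(x)_i\quad(0\le j<J,\ 1\le i\le m).
\]
The map is specified by the priors, and item 3 holds because $\tilde u_j(x)\in U$. By Lemma~\ref{lem:stable},
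\[
\KL(w(x)\|w(y))=\frac1\Sigma\sum_{j<J}T_j\cdot\KL(\tilde u_j(x)\|\tilde u_j(y))\le\frac{2J}{49}\|x-y\|+\frac{\xi}{100},
\]
which gives item 1. Since $\bar w_{j,i}=T_j(\nu_{j+1})_i/\Sigma$, Lemma~\ref{lem:telescope} gives
\[
\|x-z\|\le\tfrac1{25}+2\Sigma\cdot\big(\KL(w(x)\|\bar w)+\tfrac{\xi}{200}\big)\le\tfrac1{20}+200\,\KL(w(x)\|\bar w).\qedhere
\]
\end{proof}

\section{NNS for Polytopal Norms}\label{sec:NNS}
We now prove Theorem~\ref{thm:polytope}, which we recall.
\Polytope*
Section~\ref{sec:meta} reduces NNS in any metric space to a single step of splitting the data. Section~\ref{sec:tests} extends the embedding from the unit ball to the whole space. Sections~\ref{sec:construction} and~\ref{sec:analysis} construct and analyze the splitting step.

\subsection{NNS from splitters}\label{sec:meta}

\begin{definition}[$(c,\eps)$-splitter]\label{def:splitter}
Let $P$ be a finite nonempty subset of a metric space $(X,d_X)$. A \emph{$(c,\eps)$-splitter} for $P$ is a random structure consisting of nonempty \emph{buckets} $P_i\subseteq P$, and a procedure that maps each $x\in X$ to a list $\cL(x)$ of bucket indices and a \emph{candidate} in $P$. We require:
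\begin{enumerate}[noitemsep]
\item Always $|P_i|\le2^{-1/\eps}|P|$, and $y\in P_i$ implies $i\in\cL(y)$.
\item For every $x\in X$, $\ \E\sum_{i\in\cL(x)}|P_i|^\eps\le|P|^\eps$.
\item For every $q\in X$ and $p\in P$, with probability at least $\frac12$, either the candidate of $q$ is within distance $c\cdot d_X(q,p)$ of $q$, or $p\in P_i$ for some $i\in\cL(q)$.
\end{enumerate}
\end{definition}

In our constructions, empty buckets are discarded and omitted from all lists.

\begin{theorem}[Meta theorem: splitters to NNS]\label{thm:meta}
Suppose that distances in $X$ are computed in time $\tau$. Suppose also that every $P$ has a $(c,\eps)$-splitter that is built in time $|P|^{1+\eps}\tau$, and whose procedure takes time $|P|^\eps\tau$. Then $X$ admits a $c$-NNS with space and preprocessing time $\tilde O(n^{1+2\eps})\cdot\tau$, and query time $\tilde O(n^{2\eps})\cdot\tau$.
\end{theorem}
\begin{proof}
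Build a splitter for $P$, and recurse independently on each bucket. This gives a tree in which each node $v$ has a nonempty set $P_v$. By property 1, its depth is at most $\eps\log n$. A query descends into all the buckets on its list, and returns the closest candidate that it sees.

Let $\mathcal V_k(x)$ be the set of nodes at depth $k$ that $x$ visits. By property 2 and induction,
\[
\E\sum_{v\in\mathcal V_k(x)}|P_v|^\eps\le n^\eps.
\]
So a query spends $O(n^\eps\tau)$ time at each depth. By property 1, if $v$ has depth $k$ and $y\in P_v$, then $v\in\mathcal V_k(y)$. Summing the displayed inequality over $x\in P$ shows that the expected sum of $|P_v|^{1+\eps}$ over the nodes at depth $k$ is at most $n^{1+\eps}$. This bounds the preprocessing time, and hence the space.

Let $p$ be the nearest neighbor of $q$. At a visited node whose set contains $p$, with probability at least $\frac12$ we either find a $c$-approximate neighbor or visit a child whose set contains $p$. By the depth bound, we succeed with probability at least $2^{-(\eps\log n+1)}=n^{-\eps}/2$. Using $\lceil3n^\eps\rceil$ independent trees reduces the failure probability to $e^{-3/2}<\frac13$.
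\end{proof}

\subsection{Removing the scale}\label{sec:tests}
Let $\mu$ be a finitely supported probability measure on $\R^d$. For a point $o$, called a \emph{pivot}, let $R(o)$ be the least radius of a closed ball around $o$ of measure at least $\frac12$. We call $o$ \emph{central} if no open ball of radius $R(o)/2$ has measure greater than $\frac12$.

\begin{lemma}\label{lem:central}
Draw $k$ independent points from $\mu$, and let $o$ be one of them minimizing $R(o)$. Then $o$ is central with probability at least $1-2^{-k}$.
\end{lemma}
\begin{proof}
Take a closed ball of measure at least $\frac12$ with the smallest possible radius $R^*$. With probability at least $1-2^{-k}$ some sample lies in it, and then $R(o)\le2R^*$. As $\mu$ has finite support, an open ball of radius at most $R^*$ has the same measure as a closed ball of radius less than $R^*$ (or is empty). Its measure is therefore less than $\frac12$.
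\end{proof}

Fix $\gamma=2^{-15}$. We refer to the map in the next lemma as the \emph{test} of $(\mu,o)$, and to the coordinates of its output as \emph{tokens}.

\begin{lemma}\label{lem:test}
Let $c\ge100$, let $\mu$ be supported on $n$ points, and let $o$ be a pivot. In time $n\cdot\poly(m,\log c)$ one can deterministically compute a map $w$ from $\R^d$ to positive probability vectors, stored and evaluated in $\poly(m,\log c)$ space and time, such that with $\bar w=\E_{y\sim\mu}w(y)$:
\begin{enumerate}[noitemsep]
\item If $\|q-o\|>c\|q-p\|$, then $\KL(w(q)\|w(p))\le(J+3)/c$.
\item If $o$ is central and $q\ne o$, then $\KL(w(q)\|\bar w)\ge\gamma$.
\item $w(q)\le100m\cdot\bar w$ in every coordinate, for every $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $R=R(o)$. If $R=0$, then $\mu(\{o\})\ge\frac12$. Let $w(o)$ be a coin of bias $\frac13$, and let $w(x)$ be a coin of bias $\frac23$ for $x\ne o$. In item 1 both $p$ and $q$ differ from $o$, so the divergence is $0$. The coin $\bar w$ has bias at most $\frac12$, so item 2 follows from \eqref{eq:coin}. Item 3 is clear.

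Now assume that $R>0$, and map $\R^d$ into $K$ by
\[
\pi(x)=\frac{x-o}{r(x)},\qquad r(x)=\max\{2R,\|x-o\|\}.
\]
Since $|r(q)-r(p)|\le\|q-p\|$ and $\|p-o\|\le r(p)$,
\begin{equation}\label{eq:retract}
\|\pi(q)-\pi(p)\|\le\frac{\|q-p\|}{r(q)}+r(p)\left|\frac1{r(q)}-\frac1{r(p)}\right|\le\frac{2\|q-p\|}{r(q)}.
\end{equation}
Let $\mu'$ be the image of $\mu$ under $\pi$. Apply Theorem~\ref{thm:embedding} to $\mu'$ with $\xi=1/c$, obtaining a center $z$ and a map $w'$. Put $\phi(x)=\min\{1,4\|x-z\|\}$. The distribution $w(x)$ consists of two blocks, each of probability $\frac12$. The first is $w'(\pi(x))$, and the second is a coin of bias $(1+\phi(\pi(x)))/3$. Item 3 is again clear.

For item 1, inequality \eqref{eq:retract} gives $\|\pi(q)-\pi(p)\|\le2/c$. The divergence is at most $(2J+1)/c$ in the first block, and at most $4/c$ in the second, by \eqref{eq:coin}. Their average is at most $(J+3)/c$.

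For item 2, we first show that every open ball $B$ of radius $\frac14$ has $\mu'(B)\le\frac12$. If $B$ contains a unit vector, then all its points have norm greater than $\frac12$. Since at least half of $\mu'$ lies on points of norm at most $\frac12$, the claim holds. If $B$ contains no unit vector, then $r(x)=2R$ on $\pi^{-1}(B)$. So $\pi^{-1}(B)$ lies in an open ball of radius $R/2$, and the claim holds by centrality. In particular, $\E_{\mu'}\phi\ge\frac12$.

If $\|\pi(q)-z\|\ge\frac1{16}$, then by Theorem~\ref{thm:embedding} the divergence from $\bar w$ in the first block is at least $(\frac1{16}-\frac1{20})/200=\frac1{16000}$. Otherwise $\phi(\pi(q))<\frac14$, so the biases in the second block differ by at least $\frac1{12}$, and the divergence there is at least $\frac1{72}$. In both cases $\KL(w(q)\|\bar w)\ge\frac1{32000}\ge\gamma$.
\end{proof}

\subsection{The construction of the splitter}\label{sec:construction}
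Set
\[
c=\frac{32(J+3)}{\eps\gamma},\qquad \Lambda=\ln(100m),\qquad G=2H+\Lambda,\qquad k=\left\lceil\frac{16G}{\gamma}\right\rceil,
\]
where $H$ is the least integer satisfying
\begin{equation}\label{eq:H}
H\ge70/\eps\qquad\text{and}\qquad e^{\eps H/4}\ge\max\{8k/\eps,\ 8G^2\}.
\end{equation}
Then $H=O(\eps^{-1}\log(\Lambda/\eps))$. In particular $e^H=O_\eps(m)$ and $e^G=O_\eps(m^3)$.

\paragraph{Chains.}
A \emph{chain} is the following random process. Let $\mu_0$ be uniform on $P$. For $t=0,\dots,k-1$:
\begin{enumerate}[noitemsep]
\item Choose a pivot $o_t\in P$ as in Lemma~\ref{lem:central}, from $\lceil\log(16k)\rceil$ samples of $\mu_t$.
\item Compute the test $w_t$ of $(\mu_t,o_t)$, and its average $\bar w_t$ under $\mu_t$.
\item Draw a token $i_t$ from $\bar w_t$, and set $\mu_{t+1}(y)=\mu_t(y)\cdot w_t(y)_{i_t}/(\bar w_t)_{i_t}$.
\end{enumerate}
The \emph{score} of a point $x\in\R^d$ at time $t$ is
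\[
S_t(x)=\sum_{j<t}\ln\frac{w_j(x)_{i_j}}{(\bar w_j)_{i_j}}.
\]
Each $\mu_t$ is a probability measure, and $\mu_t(y)=e^{S_t(y)}/|P|$. Also, $e^{S_t(x)}$ is a martingale with mean $1$. Hence for every $h$,
\begin{equation}\label{eq:markov}
|\{y\in P:S_t(y)\ge h\}|\le e^{-h}|P|\qquad\text{and}\qquad\Pr[S_t(x)\ge h]\le e^{-h}.
\end{equation}

\paragraph{Buckets and candidates.}
For every integer $h\in[H,G]$, draw $M_h=\lceil e^{(1+\eps/2)h}\rceil$ independent chains. For each of them and each $t\in\{1,\dots,k\}$, create the bucket $\{y\in P:S_t(y)\ge h\}$. A point $x$ lists this bucket if $S_t(x)\ge h$. The candidate of $x$ is the closest of all the pivots, over all the chains.

We store the tests, pivots, tokens and values $(\bar w_t)_{i_t}$ of all the chains, which suffices to compute the scores of any point. There are $\poly(m)$ chains. So the splitter is built in time $|P|\cdot\poly(m)$, and its procedure takes $\poly(m)$ time.

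\subsection{Proof of Theorem~\ref{thm:polytope}}\label{sec:analysis}
We verify Definition~\ref{def:splitter}. The theorem then follows from Theorem~\ref{thm:meta}, after replacing $\eps$ by $\eps/3$.

Property 1 follows from \eqref{eq:markov}, as $e^{-H}\le2^{-1/\eps}$. For property 2, by \eqref{eq:markov} and \eqref{eq:H},
\[
\E\sum_{i\in\cL(x)}\left(\frac{|P_i|}{|P|}\right)^\eps\le\sum_{h\ge H}M_h\cdot k\cdot e^{-h}\cdot e^{-\eps h}\le2k\sum_{h\ge H}e^{-\eps h/2}\le\frac{8k}{\eps}e^{-\eps H/2}\le1.
\]

It remains to prove property 3. Fix $q\in\R^d$ and $p\in P$, and abbreviate $S_t=S_t(q)$ and $L_t=S_t(q)-S_t(p)$. We stop a chain at the first time $\sigma$ at which one of the following occurs. They are checked in this order, and the last two are checked after the pivot $o_\sigma$ is chosen.
\begin{enumerate}[noitemsep,label=(E\arabic*)]
\item $S_\sigma\ge2H$.
\item $\sigma=k$.
\item $\|q-o_\sigma\|\le c\|q-p\|$.
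\item $o_\sigma$ is not central for $\mu_\sigma$.
\end{enumerate}
For the analysis, consider the \emph{tilted chain}, in which the token $i_t$ is drawn from $w_t(q)$ rather than from $\bar w_t$. Denote its probabilities and expectations by $\Pr_q$ and $\E_q$. Every stopped history satisfies
\begin{equation}\label{eq:change}
\Pr[\text{history}]=e^{-S_\sigma}\cdot\textstyle\Pr_q[\text{history}].
\end{equation}

\paragraph{The tilted chain.}
Condition on the history up to and including the pivot $o_t$, and suppose that the chain has not stopped. Then $o_t$ is central and $\|q-o_t\|>c\|q-p\|$. By Lemma~\ref{lem:test}, the next increment of $S$ is at most $\Lambda$ and has mean $\KL(w_t(q)\|\bar w_t)\ge\gamma$. The next increment of $L$ has mean $\KL(w_t(q)\|w_t(p))\le\eps\gamma/32$. Therefore $S_\sigma\le G$ always, and
\begin{equation}\label{eq:drift}
\gamma\,\E_q\sigma\le\E_qS_\sigma\le G,\qquad\E_qL_\sigma\le\frac{\eps\gamma}{32}\E_q\sigma\le\frac{\eps}{32}\E_qS_\sigma.
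\end{equation}
By Markov's inequality, the chain stops by (E2) with probability at most $\frac1{16}$. By Lemma~\ref{lem:central} and a union bound, the same holds for (E4).

In the tilted chain, both $e^{-S_t}$ and $e^{-L_t}$ are martingales with mean $1$. Write $a^+=\max\{a,0\}$ and $a^-=\max\{-a,0\}$. As $a^-\le e^{-a}$, we obtain
\begin{equation}\label{eq:negative}
\E_qS_\sigma^-\le1\qquad\text{and}\qquad\E_qL_\sigma^+\le\frac{\eps}{32}\E_qS_\sigma+1.
\end{equation}

\paragraph{Case 1: the tilted chain stops by (E3) with probability at least $\frac18$.}
On this event $S_\sigma<2H$. By \eqref{eq:change}, an ordinary chain stops by (E3) with probability at least $e^{-2H}/8\ge1/M_{2H}$. So with probability at least $1-\frac1e$, one of the $M_{2H}$ chains drawn for $h=2H$ contains a pivot within distance $c\|q-p\|$ of $q$.

\paragraph{Case 2: otherwise.}
Now the tilted chain stops by (E1) with probability at least $\frac34$, and \eqref{eq:negative} gives $\E_qS_\sigma\ge\frac32H-1$. Let $\mathcal E$ be the event that it stops by (E1) and that $L_\sigma\le\frac\eps8S_\sigma$. For every outcome,
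\[
S_\sigma\le G\cdot\mathbf 1_{\mathcal E}+\frac8\eps L_\sigma^++2H\cdot\mathbf 1_{\text{not (E1)}}.
\]
Taking expectations and using \eqref{eq:negative} and \eqref{eq:H},
\[
G\cdot{\textstyle\Pr_q}[\mathcal E]\ \ge\ \frac34\E_qS_\sigma-\frac8\eps-\frac H2\ \ge\ \frac58H-\frac34-\frac8\eps\ \ge\ \frac H2\ \ge\ 1.
\]
On $\mathcal E$, the integer $\lfloor(1-\frac\eps8)S_\sigma\rfloor$ lies in $[H,G]$. So there is an integer $h\in[H,G]$ for which the event
\[
\mathcal E_h=\mathcal E\cap\left\{\lfloor(1-\tfrac\eps8)S_\sigma\rfloor=h\right\}
\]
has $\Pr_q[\mathcal E_h]\ge1/G^2$. On $\mathcal E_h$, both $S_\sigma(q)$ and $S_\sigma(p)=S_\sigma-L_\sigma$ are at least $h$, while $S_\sigma\le(1+\frac\eps4)h+2$. By \eqref{eq:change} and \eqref{eq:H},
\[
\Pr[\mathcal E_h]\ \ge\ \frac{e^{-(1+\eps/4)h-2}}{G^2}\ \ge\ e^{-(1+\eps/2)h}\ \ge\ \frac1{M_h}.
\]
So with probability at least $1-\frac1e$, the event $\mathcal E_h$ occurs in one of the $M_h$ chains drawn for $h$. The bucket of that chain at time $\sigma$ contains $p$ and is listed by $q$. This proves property 3. \qed

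\section{The Earth Mover's Distance}

\subsection{Finite ground metrics}
\Finite*
\begin{proof}
Subtract one fixed probability measure from the data and from the queries. Now apply Theorem~\ref{thm:polytope} to the transport norm, whose unit ball is the convex hull of fewer than $N^2$ vectors.
\end{proof}

\subsection{High dimensional point sets}
\PointSets*
Let $\rho$ denote the $\ell_r$ distance. We use the following form of locality sensitive hashing.

\begin{fact}[\cite{DIIM04}]\label{fact:LSH}
Fix $r\in[1,2]$ and $\alpha\in(0,1)$. For every sufficiently small $\zeta>0$ there is a random function $g$ on $\R^d$, sampled and evaluated in time $O_{\alpha,r}(d\log\frac1\zeta)$, such that $\Pr[g(a)=g(b)]\le\zeta$ if $\rho(a,b)\ge1$, and $\Pr[g(a)=g(b)]\ge\zeta^\alpha$ if $\rho(a,b)\le\alpha/4$.
\end{fact}

Indeed, for distance ratio $4/\alpha$, the family of \cite{DIIM04} has collision probabilities $p_1>p_2$, independent of $d$, with $p_1\ge p_2^{\alpha/2}$. For $\zeta\le p_2$, concatenate the least number of copies that brings the far collision probability down to $\zeta$.

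We construct a splitter. Set $\alpha=\eps/8$, $C=32/\alpha$, and $\beta=\beta_0/s$, where $\beta_0\le2^{-1/\eps}$ is a sufficiently small constant depending on $\eps$ and $r$. We apply Fact~\ref{fact:LSH} with $\zeta=\beta^4$, so that $\zeta^\alpha=\beta^{\eps/2}$.

\paragraph{Landmarks.}
Draw $\lceil\frac2\beta\ln(10s)\rceil$ measures from $P$, uniformly and independently, and let $Z$ be the union of their supports. Let $f(a)=\rho(a,Z)$. For a measure $x$, put $e(x)=\sum_ax(a)f(a)$, and let $\hat x$ be obtained by moving each point in the support of $x$ to a nearest point of $Z$. Then
\[
\EMD(x,\hat x)\le e(x)\qquad\text{and}\qquad|e(x)-e(y)|\le\EMD(x,y),
\]
where the second inequality holds because $f$ is $1$-Lipschitz.

\paragraph{Candidates.}
Represent $x$ by the pair $(\hat x,e(x))$, with the distance
\[
D(x,y)=\EMD(\hat x,\hat y)+|e(x)-e(y)|.
\]
This distance comes from the $\ell_1$ sum of the transport norm on $Z$ and the real line. The unit ball of that norm is the convex hull of at most $|Z|^2+2=\poly(s)$ vectors. By Theorem~\ref{thm:polytope} we can build a $c_0$-NNS for $P$ under $D$, with $c_0=O_\eps(\log\log s)$. The candidate of $x$ is the answer of this data structure.

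\paragraph{Buckets.}
Repeat the following $\lfloor\beta^{-\eps}\rfloor$ times, independently. Draw $g$ from Fact~\ref{fact:LSH}, and draw $\eta\in[0,1]$ uniformly. Give each point $a$ with $f(a)>0$ the \emph{scale} $j(a)=\lfloor\log f(a)-\eta\rfloor$, and the \emph{key}
\[
\kappa(a)=\big(j(a),\ g(a/2^{j(a)})\big).
\]
Note that $2^{j(a)}\le f(a)<2^{j(a)+2}$. A key is \emph{light} if at most $\beta|P|$ measures of $P$ have a support point with that key. The weight of a key $\kappa$ in a measure $x$ is
\[
W_x(\kappa)=\frac1{e(x)}\sum_{a:\,\kappa(a)=\kappa}x(a)f(a),
\]
with $W_x=0$ if $e(x)=0$. For each light key $\kappa$ that occurs in the data, draw $\theta_\kappa\in(0,1]$ uniformly, and create the bucket $\{y\in P:W_y(\kappa)\ge\theta_\kappa\}$. A measure $x$ lists this bucket if $W_x(\kappa)\ge\theta_\kappa$.

\begin{lemma}\label{lem:EMDsplitter}
This is a $(c,\eps)$-splitter for $c=2C+(2C+3)c_0$.
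\end{lemma}
\begin{proof}
Every bucket has size at most $\beta|P|$, so property 1 holds. Since $\sum_\kappa W_x(\kappa)\le1$, each repetition adds at most one bucket to $\cL(x)$ in expectation. Property 2 follows.

For property 3, fix $q$ and $p\in P$, and let $\lambda=\EMD(q,p)$. Say that $Z$ is \emph{good} if, for every $b$ in the support of $p$, at most $\beta|P|/2$ measures of $P$ have a support point at distance less than $f(b)$ from $b$. For a fixed $b$, order $P$ by the distance of the support from $b$. The condition holds as soon as one of the first $\lceil\beta|P|/2\rceil$ measures is sampled, and this fails with probability at most $\frac1{10s}$. Thus $Z$ is good with probability at least $\frac9{10}$. Fix a good $Z$. It suffices to show that we then succeed with probability at least $\frac23$.

\emph{Case 1: $e(q)\le C\lambda$.} Here $e(p)\le(C+1)\lambda$, and so
\[
D(q,p)\le\big(e(q)+\lambda+e(p)\big)+\lambda\le(2C+3)\lambda.
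\]
With probability at least $\frac23$, the candidate $y$ satisfies $D(q,y)\le c_0(2C+3)\lambda$. In that case
\[
\EMD(q,y)\le e(q)+\EMD(\hat q,\hat y)+e(y)\le2e(q)+D(q,y)\le c\lambda.
\]

\emph{Case 2: $e(q)>C\lambda$.} Here $0<e(p)\le2e(q)$. Let $\Gamma$ be an optimal coupling of $q$ and $p$. Call a pair $(a,b)$ in its support \emph{tight} if $f(a)>0$ and $\rho(a,b)\le\frac2Cf(a)$. The other pairs contribute at most $\frac C2\lambda<\frac12e(q)$ to the sum $\sum\Gamma(a,b)f(a)=e(q)$. Hence
\begin{equation}\label{eq:tight}
\sum_{(a,b)\text{ tight}}\Gamma(a,b)f(a)\ge\tfrac12e(q).
\end{equation}

Consider one repetition and one tight pair $(a,b)$. We have $|\log f(a)-\log f(b)|\le\frac12$, so $j(a)=j(b)$ with probability at least $\frac12$. Fix such an $\eta$, and let $j$ be the common scale. Then $\rho(a,b)/2^j\le8/C=\alpha/4$, and so $\kappa(a)=\kappa(b)$ with probability at least $\beta^{\eps/2}$.

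A point at distance at least $f(b)\ge2^j$ from $b$ receives the key $\kappa(b)$ with probability at most $\beta^4$. The expected number of data measures containing such a point with key $\kappa(b)$ is therefore at most $s\beta^4|P|\le\beta^3|P|$. As $Z$ is good, Markov's inequality shows that $\kappa(b)$ fails to be light with probability at most $2\beta^2\le\frac12\beta^{\eps/2}$. Altogether, the event $A_{ab}$ that $\kappa(a)=\kappa(b)$ and this key is light has probability at least $\frac14\beta^{\eps/2}$.

Tight pairs satisfy $f(b)/e(p)\ge f(a)/(4e(q))$. It follows that
\[
Y:=\sum_{\kappa\text{ light}}\min\{W_q(\kappa),W_p(\kappa)\}\ \ge\ \frac1{4e(q)}\sum_{(a,b)\text{ tight}}\Gamma(a,b)f(a)\cdot\mathbf 1_{A_{ab}}.
\]
By \eqref{eq:tight}, $\E Y\ge\beta^{\eps/2}/32$. Given the keys, the thresholds $\theta_\kappa$ are independent. So $q$ lists a bucket containing $p$ with conditional probability at least $1-e^{-Y}\ge Y/2$, where we used $Y\le1$. Each repetition thus succeeds with probability at least $\beta^{\eps/2}/64$. For small enough $\beta_0$, one of the $\lfloor\beta^{-\eps}\rfloor$ repetitions succeeds with probability at least $\frac23$.
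\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pointsets}]
Store the keys in a search tree. By Theorem~\ref{thm:polytope}, the splitter is built in time $|P|^{1+\eps}\poly(s,d)$, and its procedure takes time $|P|^\eps\poly(s,d)$. Apply Lemma~\ref{lem:EMDsplitter} and Theorem~\ref{thm:meta}, and replace $\eps$ by $\eps/3$.
\end{proof}

\subsection{Spanners}
We use the following reduction.

\begin{theorem}[\cite{APSZ26}]\label{thm:APSZ}
Consider an $n$-point metric space with aspect ratio $\Phi$. Suppose that for any two of its subsets, one can find for all the points of the first a $c$-approximate nearest neighbor in the second, in time $\tau$ and with probability at least $1-\frac1n$. Then for every integer $k\ge1$, an $O(ck)$-spanner with $\tilde O(kn^{1+1/2k}\log\Phi)$ edges can be constructed with high probability in time $\tilde O(\tau kn^{1/k}\log\Phi)$.
\end{theorem}

Taking $O(\log n)$ independent copies of the data structure of Theorem~\ref{thm:pointsets} meets the hypothesis with $\tau=\tilde O(n^{1+\eps})\poly(s,d)$. Choosing $k=\lceil1/\eps\rceil$ and rescaling $\eps$ gives the following.

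\begin{corollary}\label{cor:spanner}
Fix $\eps\in(0,1)$ and $r\in[1,2]$. Given $n$ probability measures, each supported on at most $s$ points of $\ell_r^d$, with aspect ratio $\Phi$ under EMD, one can construct with high probability an $O_\eps(\log\log s)$-spanner with $O(n^{1+\eps}\log\Phi)$ edges in time $n^{1+\eps}\poly(s,d)\log\Phi$.
\end{corollary}

\begin{remark}
We do not prove a matching lower bound. In particular, it remains open whether EMD over the plane admits constant approximation with polynomial space and sublinear query time. It would also be interesting to unify Theorem~\ref{thm:polytope} with Indyk's theorem, by obtaining approximation $O(\log\log m)$ for every norm whose unit ball is a projection of a polytope with $m$ facets.
\end{remark}

{\small
\begin{thebibliography}{ANNRW18b}

\bibitem[ACP08]{ACP08} A. Andoni, D. Croitoru, and M. P\u{a}tra\c{s}cu. Hardness of nearest neighbor under L-infinity. In \emph{FOCS}, 2008.

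\bibitem[ADIW09]{ADIW09} A. Andoni, K. Do Ba, P. Indyk, and D. Woodruff. Efficient sketches for earth-mover distance, with applications. In \emph{FOCS}, 2009.

\bibitem[AIK08]{AIK08} A. Andoni, P. Indyk, and R. Krauthgamer. Earth mover distance over high-dimensional spaces. In \emph{SODA}, 2008.

\bibitem[AIR18]{AIR18} A. Andoni, P. Indyk, and I. Razenshteyn. Approximate nearest neighbor search in high dimensions. In \emph{Proceedings of the ICM}, 2018.

\bibitem[ALRW17]{ALRW17} A. Andoni, T. Laarhoven, I. Razenshteyn, and E. Waingarten. Optimal hashing-based time-space trade-offs for approximate near neighbors. In \emph{SODA}, 2017.

\bibitem[AN25]{AN25} A. Andoni and N. Shekel Nosatzki. Embeddings into similarity measures for nearest neighbor search. In \emph{FOCS}, 2025.

\bibitem[ANNRW18a]{ANNRW18a} A. Andoni, A. Naor, A. Nikolov, I. Razenshteyn, and E. Waingarten. Data-dependent hashing via nonlinear spectral gaps. In \emph{STOC}, 2018.

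\bibitem[ANNRW18b]{ANNRW18b} A. Andoni, A. Naor, A. Nikolov, I. Razenshteyn, and E. Waingarten. H\"older homeomorphisms and approximate nearest neighbors. In \emph{FOCS}, 2018.

\bibitem[APSZ26]{APSZ26} A. Andoni, M. Paez, K. Singal, and T. Zhang. Fast geometric spanners via approximate nearest neighbor search. arXiv:2609.26934, 2026.

\bibitem[Ari72]{Ari72} S. Arimoto. An algorithm for computing the capacity of arbitrary discrete memoryless channels. \emph{IEEE Trans. Inf. Theory}, 18(1), 1972.

\bibitem[BDGL16]{BDGL16} A. Becker, L. Ducas, N. Gama, and T. Laarhoven. New directions in nearest neighbor searching with applications to lattice sieving. In \emph{SODA}, 2016.

\bibitem[Bla72]{Bla72} R. Blahut. Computation of channel capacity and rate-distortion functions. \emph{IEEE Trans. Inf. Theory}, 18(4), 1972.

\bibitem[Cha02]{Cha02} M. Charikar. Similarity estimation techniques from rounding algorithms. In \emph{STOC}, 2002.

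\bibitem[CP17]{CP17} T. Christiani and R. Pagh. Set similarity search beyond MinHash. In \emph{STOC}, 2017.

\bibitem[CT93]{CT93} G. Chen and M. Teboulle. Convergence analysis of a proximal-like minimization algorithm using Bregman functions. \emph{SIAM J. Optim.}, 3(3), 1993.

\bibitem[Cut13]{Cut13} M. Cuturi. Sinkhorn distances: lightspeed computation of optimal transport. In \emph{NIPS}, 2013.

\bibitem[DIIM04]{DIIM04} M. Datar, N. Immorlica, P. Indyk, and V. Mirrokni. Locality-sensitive hashing scheme based on $p$-stable distributions. In \emph{SoCG}, 2004.

\bibitem[Fil23]{Fil23} A. Filtser. Labeled nearest neighbor search and metric spanners via locality sensitive orderings. In \emph{SoCG}, 2023. arXiv:2211.11846.

\bibitem[FRT04]{FRT04} J. Fakcharoenphol, S. Rao, and K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.}, 69(3), 2004.

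\bibitem[GLS88]{GLS88} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[HJMR10]{HJMR10} P. Harsha, R. Jain, D. McAllester, and J. Radhakrishnan. The communication complexity of correlation. \emph{IEEE Trans. Inf. Theory}, 56(1), 2010.

\bibitem[Ind01]{Ind01} P. Indyk. On approximate nearest neighbors under $\ell_\infty$ norm. \emph{J. Comput. Syst. Sci.}, 63(4), 2001.

\bibitem[IT03]{IT03} P. Indyk and N. Thaper. Fast image retrieval via embeddings. In \emph{Workshop on Statistical and Computational Theories of Vision}, 2003.

\bibitem[JWZ24]{JWZ24} R. Jayaram, E. Waingarten, and T. Zhang. Data-dependent LSH for the earth mover's distance. In \emph{STOC}, 2024.

\bibitem[KN06]{KN06} S. Khot and A. Naor. Nonembeddability theorems via Fourier analysis. \emph{Math. Ann.}, 334(4), 2006.

\bibitem[KNT21]{KNT21} D. Kush, A. Nikolov, and H. Tang. Near neighbor search via efficient average distortion embeddings. In \emph{SoCG}, 2021.

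\bibitem[Nao21]{Nao21} A. Naor. An average John theorem. \emph{Geom. Topol.}, 25(4), 2021.

\bibitem[NS07]{NS07} A. Naor and G. Schechtman. Planar earthmover is not in $L_1$. \emph{SIAM J. Comput.}, 37(3), 2007.

\bibitem[Orl93]{Orl93} J. Orlin. A faster strongly polynomial minimum cost flow algorithm. \emph{Oper. Res.}, 41(2), 1993.

\bibitem[TZ05]{TZ05} M. Thorup and U. Zwick. Approximate distance oracles. \emph{J. ACM}, 52(1), 2005.

\end{thebibliography}}

\end{document}
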